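# Gradings, almost split sequences and the second Brauer–Thrall conjecture for orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be an order in a separable algebra over a complete discrete valuation ring with infinite residue field. We prove the second Brauer–Thrall conjecture for $\Lambda$: if there are infinitely many indecomposable lattices, then for infinitely many $n$ there are infinitely many of rank $n$. A version for $p$-adic orders follows. We also prove that every bipartite bimodule problem of infinite type over an infinite field has infinitely many indecomposable objects of one size. This applies to filtered modules over quasi-hereditary algebras, and to graded modules and perfect complexes over graded algebras given by locally finite quivers. The proof lifts an indecomposable object through a tower of $\mathbb Z$-gradings, at the top of which almost split sequences show that it is a brick.

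## Introduction

Gradings, coverings and almost split sequences are the main tools for deciding the representation type of an algebra. With covering theory in view, Lin and Liu [15] developed them for graded algebras given by locally finite quivers. The basic structural question about representation type is the second Brauer–Thrall conjecture: must a category with infinitely many indecomposable objects have infinitely many of the same size?

For modules over a finite dimensional algebra over an algebraically closed field, Nazarova and Roiter [16] attacked the conjecture through vector space categories. The first complete proof is due to Bautista [3] and rests on the multiplicative basis theorem [4]; see the survey [7]. That theorem says nothing directly about lattices over orders or about general matrix problems. These form subcategories of module categories which are usually wild, and the passage to subcategories is a problem in its own right; see [23]. For orders, the conjecture is known in special classes such as commutative ones; see [14]. An analogue of Smalø's inductive step [24] is proved in [11], but it presupposes one infinite family. As far as we know, the existence of that family was open even for orders over $\mathbb C[[x]]$.

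We prove the conjecture for all orders in separable algebras over complete discrete valuation rings with infinite residue field; see (5.2.1). For finite residue fields, see (5.3.1). We also prove the existence of an infinite family in every bipartite bimodule problem of infinite type; see (4.2.1). In the setting of [15], this shows that if infinitely many indecomposable perfect complexes have graded Betti numbers supported in a given finite set, then infinitely many have the same graded Betti numbers; see (4.2.2). We use neither [3] nor [4], and no classification lists other than Dynkin diagrams.

In Section 1, we show that a large positive vector with small value under a weakly positive quadratic form has a long line in its support; see (1.3.2). This replaces Bongartz's list of large sincere algebras [6].

In Section 2, we describe the vector space categories having finitely many representations in each dimension; see (2.3.1) and (2.4.1). For categories of finite type over an algebraically closed field, such a description is due to Roiter and Sergeichuk [22].

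In Section 3, we lift an indecomposable representation through successive $\mathbb Z$-gradings until none is left; see (3.2.2). The idea comes from Papakyriakopoulos's tower [17]. A rank count then yields a separation property in the sense of Bautista and Larrión [5], and almost split sequences show that the lift is a brick; see (3.4.1). This gives the conjecture for vector space categories; see (3.5.1).

In Section 4, we reduce bimodule problems to vector space categories, extending the reduction for algebras of Gabriel and Roiter [12, §9]. In Section 5, we apply the same reduction to orders.

## 1. Preliminaries

Throughout, $R$ is a complete commutative noetherian local ring whose residue field $k$ is infinite, except in (5.3). An *artin algebra* is an $R$-algebra of finite length. Categories and functors are $R$-linear, and morphism modules are finitely generated. Idempotents split in our additive categories, so these are Krull–Schmidt. Objects are counted up to isomorphism. An additive category is *finite* if it has finitely many indecomposable objects. A *brick* is an object whose endomorphism ring is a division ring.

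### 1.1. Bimodule problems

Let $\mathcal N$ be a finite additive category, $A$ an artin algebra and $W:\mathcal N\to\operatorname{mod}A$ a functor. The objects of $\mathcal S(W)$ are the pairs $(N,U)$ with $U$ a submodule of $W(N)$. Its morphisms are the $f:N\to N'$ with $W(f)U\subseteq U'$. A full subcategory of $\mathcal S(W)$ is *discrete* if it has finitely many objects $(N,U)$ for each $N$.

One may instead classify maps $P\to W(N)$ with $P$ finitely generated projective. This *matrix form* is the usual bipartite bimodule problem. Such a map is the direct sum of a projective cover of its image and a map $P'\to0$. So the two forms are discrete, or finite, together. Factoring out the morphisms killed by $W$ does not affect these properties either.

**1.1.1. Lemma.** *Let $R=k$, and let $L/k$ be a finite separable extension. If $\mathcal S(W)$ is discrete, then so is $\mathcal S(W\otimes L)$. If $\mathcal S(W\otimes L)$ is finite, then so is $\mathcal S(W)$.*

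*Proof.* Here $W\otimes L$ is defined on the idempotent completion of $\mathcal N\otimes L$. By separability, an object over $L$ is a summand of the extension of its restriction to $k$. An object over $k$ is a summand of the restriction of its extension. Apply the Krull–Schmidt theorem. ∎

### 1.2. Orbits

The following tangent space argument is in the manner of Richardson [19].

**1.2.1. Lemma.** *Let $E,E'$ be finite dimensional $k$-algebras, not both zero. Let $V$ be a finite dimensional $E'$-$E$-bimodule with finitely many orbits under $E'^\times\times E^\times$. Then every subspace $V_0$ contains an element $\varphi$ with $V_0\subseteq E'\varphi+\varphi E$. In particular, $\dim V<\dim E+\dim E'$.*

*Proof.* Since $V_0$ is Zariski dense in $V_0\otimes\bar k$, one orbit over $\bar k$ contains a dense open subset of $V_0\otimes\bar k$. Choose $\varphi\in V_0$ in this subset. The tangent space to the orbit at $\varphi$ contains $V_0\otimes \bar k$. It is the image of $(\alpha,\beta)\mapsto\alpha\varphi-\varphi\beta$, because the stabilizer of $\varphi$ is open in the kernel of this map. The kernel contains $(1,1)$, whence the strict inequality. ∎

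A *species* is a finite dimensional bimodule $I$ over two finite dimensional semisimple $k$-algebras. Its representations are the module maps $I\otimes B\to Z$.

**1.2.2. Corollary.** *Suppose that a species has finitely many representations in each dimension. Then it has finitely many indecomposable representations. They are bricks, and can be numbered so that $\operatorname{Hom}(T_j,T_i)=0$ for $j>i$.*

*Proof.* By (1.2.1), the Tits form is positive on nonzero nonnegative vectors. So the valued graph is a union of Dynkin diagrams, and [9] applies. ∎

### 1.3. Quadratic forms

Let $q$ be an integral quadratic form on $\mathbb Z^n$, with standard basis $e_i$, and put $(x,y)=q(x+y)-q(x)-q(y)$. The form is *weakly positive* if $q(d)>0$ for all nonzero $d\in\mathbb N^n$. Its *graph* joins $i\ne j$ when $(e_i,e_j)\ne0$. A *line* of length $\ell$ is a sequence of $\ell$ distinct indices in which $(e_i,e_j)<0$ for consecutive terms and $(e_i,e_j)=0$ for all other distinct terms. The first lemma is Drozd's [10].

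**1.3.1. Lemma.** *If $q$ is weakly positive, then for each $C$ only finitely many $d\in\mathbb N^n$ satisfy $q(d)\le C$.*

*Proof.* By continuity, $q\ge0$ on nonnegative real vectors. A zero of $q$ among them lies in the radical of the restriction of $q$ to its support. This radical is a rational subspace, so a nontrivial real zero would give a nonnegative integral one. Hence $q(d)\ge\epsilon|d|^2$ on $\mathbb N^n$ for some $\epsilon>0$. ∎

**1.3.2. Proposition.** *Given $C$ and $\ell$, there is a bound $B$ with the following property. Let $q$ be weakly positive, with $q(e_i)$ dividing $(e_i,e_j)$ and $|(e_i,e_j)|\le C$ for all $i,j$. Suppose that all vertices of its graph have degree at most $C$. If $d$ has positive integer entries, $q(d)\le C$ and $\sum d_i>B$, then $q$ has a line of length $\ell$.*

*Proof.* There are finitely many such forms for each $n$. By (1.3.1), we may therefore assume $n$ as large as we wish. Fix $r\ge\max(240,4\ell+8)$. Call a ball of radius $r$ in the graph *good* if $q$ is positive semidefinite on it and $(d,e_j)=0$ for all its vertices $j$.

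Only finitely many forms occur on balls. So there is $\eta>0$, depending only on $C$ and $r$, such that every ball which is not good supports a real vector $z$ with
$$|z_j|\le1\quad\text{and}\quad(d,z)+q(z)\le-\eta.$$
Indeed, take $z=\pm e_j/2q(e_j)$ if $(d,e_j)\ne0$, and otherwise take a vector with negative value. For large $n$, there are more than $C/\eta$ pairwise disjoint and nonadjacent balls. If none were good, adding their vectors $z$ to $d$ would give a nonnegative real vector with negative value. Thus there is a good ball, say with centre $i$.

Put $z_0=e_i$. Suppose that $s<r$ and that $0\ne z_s\in\mathbb N^n$ is supported within distance $s$ of $i$. Then $\sum_jd_j(e_j,z_s)=(d,z_s)=0$, and some term is positive since $q(z_s)>0$. Choose $j$ with $(e_j,z_s)<0$ and put $z_{s+1}=z_s+e_j$. This defines $z_0,\dots,z_r$, and the support $S$ of $z_r$ is connected.

Consider the euclidean space $\mathbb R^S/\operatorname{rad}(q|_S)$. The reflections in the $e_j$ preserve the lattice spanned by the $e_j$, so they generate a finite group. The orbits of the $e_j$ form an irreducible root system, possibly not reduced. By weak positivity, no nonzero element of $\mathbb N^S$ vanishes in this space. Hence $z_0,\dots,z_r$ are distinct roots. As $r\ge240$, the root system is of type $A$, $B$, $C$, $D$ or $BC$. Every root is therefore a sum of two elements of $\{0,\pm\varepsilon_1,\pm\varepsilon_2,\dots\}$, where the $\varepsilon_a$ are orthogonal.

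Write $z_s=\alpha+\beta$ in this way. If $(e_j,z_s)<0$, then up to exchanging $\alpha$ and $\beta$ we have $e_j=\gamma-\alpha$ and $z_{s+1}=\gamma+\beta$. So one of the two summands runs through a sequence $\alpha_0,\dots,\alpha_m$, with $m\ge r/2$, whose successive differences are among the $e_j$. The $\alpha_a$ are distinct.

We cannot have both $\alpha_a=-\alpha_b$ in the first half of the sequence and $\alpha_{a'}=-\alpha_{b'}$ in the second, where $a=b$ or $a'=b'$ is allowed. Otherwise $(\alpha_{a'}-\alpha_a)+(\alpha_{b'}-\alpha_b)=0$, against weak positivity. So one half consists of nonzero orthogonal vectors, and their successive differences form the required line. ∎

## 2. Vector space categories

In this section we determine the local structure of a discrete vector space category. Here and in Section 3, $K$ is a finite purely inseparable extension of $k$, of degree $\kappa$.

### 2.1. Representations

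A *coloured space* is a finite dimensional $K$-space graded by a finite set $C$ of *colours*. A *vector space category* $\mathcal V$ has as objects finitely many nonzero coloured spaces. Each $\mathcal V(X,Y)$ is a $k$-space of colour-preserving $K$-linear maps. The objects are pairwise nonisomorphic and have local endomorphism rings. We write $\operatorname{rad}(X,Y)$ for the radical.

A *representation* is a colour-preserving $K$-linear map $\varphi:N\to U$, with $N\in\operatorname{add}\mathcal V$ and $U$ a coloured space. Morphisms are commutative squares. Passing to $\ker\varphi$ identifies this classification problem with that of (1.1) for $A=K^C$, apart from the one-dimensional representations $S_c=(0\to K)$ with $c\in C$. We call $\mathcal V$ *discrete* if that problem is discrete.

The *dimension vector* of $\varphi$ records the multiplicities of the objects in $N$ and of the colours in $U$. The *Tits form* is
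$$q=\dim_k\operatorname{End}_{\mathcal V}N+\dim_k\operatorname{End}_{K^C}U-\dim_k\operatorname{Hom}_{K^C}(N,U).$$
Clearly $q(\underline{\dim}\,M)\le\dim_k\operatorname{End}M$ for every representation $M$. If $\mathcal V$ is discrete, then $q$ is weakly positive by (1.2.1).

Let $G$ be the sum of the objects, $E=\operatorname{End}_{\mathcal V}G$, and $\Sigma=\left(\begin{smallmatrix}E&G\\0&K^C\end{smallmatrix}\right)$. Then $\operatorname{rep}\mathcal V$ is the category of finite dimensional right $\Sigma$-modules whose $E$-part is projective. The indecomposable projective modules are the $S_c$ and the $P_X=(1:X\to X)$.

*For the rest of this section, $\mathcal V$ is discrete with one colour, and each $\operatorname{End}X/\operatorname{rad}(X,X)$ is a purely inseparable field extension of $k$.*

### 2.2. Objects

**2.2.1. Lemma.** *Let $N\in\operatorname{add}\mathcal V$ be decomposed as a $K$-space into $N_0\oplus N_1\oplus\dots\oplus N_r$, where $r\ge1$ and the blocks $N_1,\dots,N_r$ have dimensions $n_i>0$. Let $e\kappa$ be the $k$-dimension of the image of $\operatorname{End}_{\mathcal V}N$ under $\beta\mapsto(\beta_{11},\dots,\beta_{rr})$. Then $\sum n_i^2<4e$.*

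*Proof.* Put $U_i=K^{n_i}$. Apply (1.2.1) to $V=\operatorname{Hom}_K(N^2,\bigoplus U_i)$ and $V_0=\bigoplus_i\operatorname{Hom}_K(N_i^2,U_i)$. Taking diagonal blocks, we see that $(\alpha_{ii},\beta_{ii})_i\mapsto(\alpha_{ii}\varphi_i-\varphi_i\beta_{ii})_i$ maps onto $V_0$, with nonzero kernel. Hence $2\sum n_i^2<\sum n_i^2+4e$. ∎

**2.2.2. Lemma.** *Every object $X$ is of one of the following kinds.*

(1) *Thin: $\operatorname{End}X$ is a field, and $X$ is one-dimensional over $K$ or over $\operatorname{End}X$.*

(2) *Thick: $X$ has a basis $x_1,\dots,x_n$ with $n=2$ or $3$. Every endomorphism is a scalar $a\in K$ plus a map sending each $x_i$ into $\langle x_{i+1},\dots,x_n\rangle$. All scalars $a$ occur, and the shift $x_i\mapsto x_{i+1}$ is an endomorphism.*

*Proof.* Put $J=\operatorname{rad}(X,X)$ and $D=\operatorname{End}X/J$. Let the nonzero layers $J^{i-1}X/J^iX$ have dimension $n_i$ over $K$ and $b_i$ over $D$. Taking complements for the layers as blocks in (2.2.1), we get $\sum n_ib_i\le3$. If there is one layer, then $J=0$ and (1) holds.

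Otherwise some $n_ib_i$ equals $1$. Then $[D:k]=\kappa$, and all $n_i=b_i=1$. Each layer gives a $k$-isomorphism $D\to K$, and these agree by pure inseparability. Some $t\in J$ induces a nonzero map between any two consecutive layers. Take $x_i=t^{i-1}x_1$ with $x_1\notin JX$. ∎

A thick object is a *double* or a *triple* according as $n=2$ or $3$. It is uniserial over $\operatorname{End}X$, and so is its dual. Its *points* are the lines $Kx_i$, again denoted by $x_i$. A thin object is its own single point.

For points $x\subseteq X$ and $y\subseteq Y$, write $x>y$ if some radical morphism has a nonzero component at the *position* $(x,y)$. Equivalently, $y\subseteq\operatorname{rad}(X,Y)x$. Thus $>$ is a strict partial order. Write $x\parallel y$ for distinct incomparable points. A *cycle* is a sequence $(x_i,x_i')_{i\in\mathbb Z/m}$, where $x_i\ne x_i'$ are points of a thick object $X_i$ and $x_i'\parallel x_{i+1}$. Repetitions are allowed.

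**2.2.3. Lemma.** *There are no cycles. Moreover, let $X$ be a triple.*

(1) *Its points are comparable with all points of triples.*

(2) *No point of a thick object is incomparable with two points of $X$.*

(3) *No thin object is incomparable with all three points of $X$.*

*Proof.* In each case we contradict (2.2.1). For a cycle, take $N=\bigoplus X_i$ with blocks $x_i'\oplus x_{i+1}$. Then $\sum n_i^2=4m$ and $e\le m$.

(1) If $x\parallel y$ with $y$ in a triple $Y$, take $N=X\oplus Y$. The blocks are $x\oplus y$ and the four other points. Then $\sum n_i^2=8$ and $e\le2$.

(2) Let $x,x',x''$ be the points of $X$. Let $y\ne y'$ be points of $Y$ with $y\parallel x$ and $y\parallel x'$. Take $N=X^2\oplus Y\oplus Y$. The blocks are $x^2\oplus y$ and $y'$ using the first copy of $Y$, then $x'^2\oplus y$ and $y'$ using the second, and finally $x''^2$. Then $\sum n_i^2=24$ and $e\le6$.

(3) If $Y$ is such an object, of $K$-dimension $n$, take $N=X^{3n}\oplus Y^3$ with three blocks $x_i^{3n}\oplus Y$. Then $\sum n_i^2=48n^2$ and $e\le9n^2+3n$. ∎

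### 2.3. Morphisms

Put $H(X,Y)=\bigoplus_{x>y}\operatorname{Hom}_K(x,y)$, where $x$ and $y$ run through the points of $X$ and $Y$.

Let $X,Y$ be thick, of dimensions $n,m$. Identify $\operatorname{Hom}_K(X,Y)$ with $K[s,t]/(s^m,t^n)$, so that the matrix unit $x_i\mapsto y_j$ is $s^{j-1}t^{n-i}$. Then $s$ and $t$ act by composition with the shifts, and $H=H(X,Y)$ is a monomial ideal. We call its minimal monomial generators *corners*, and put $\mathfrak m=(s,t)$.

**2.3.1. Proposition.** (1) *If exactly one of $X,Y$ is thick, then $\operatorname{rad}(X,Y)=H(X,Y)$.*

(2) *If both are thick, then $\operatorname{rad}(X,Y)$ is either $H(X,Y)$ or a $K$-hyperplane in it whose equation involves only the coefficients of two or three corners.*

*Proof.* (1) Let $X$ be thick and $Y$ thin; the other case is dual. If $\dim_KY=1$, then $\mathcal V(X,Y)$ is an $\operatorname{End}X$-submodule of the dual of $X$. Otherwise $K\subseteq D=\operatorname{End}Y$, and $\mathcal V(X,Y)$ is an ideal of $\operatorname{Hom}_K(X,Y)\cong D[t]/(t^n)$. In both cases it consists of all maps vanishing on some term of the radical series of $X$.

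(2) Put $M=\operatorname{rad}(X,Y)$, and let $M_i$ be the image of $M\cap\mathfrak m^iH$ in $\mathfrak m^iH/\mathfrak m^{i+1}H$. By (2.2.2), $M_i$ is a $K$-subspace and $sM_i+tM_i\subseteq M_{i+1}$. Some $v\in M_0$ has all its corner coefficients nonzero. We claim that $M_1=\mathfrak mH/\mathfrak m^2H$. This is clear if there is at most one corner.

Suppose that there are two corners $\mu=s^at^c$ and $\nu=s^bt^d$, with $a<b$ and $c>d$. If $b=m-1$, then $s\nu=0$, so $s\mu\in M_1$. Moreover, either $c=d+1$ and $t\nu$ is a multiple of $s\mu$, or $c=2$ and $t\mu=0$. Using $tv$, we obtain the claim. The case $c=n-1$ is symmetric.

There remains the case $m=n=3$ and $H=\mathfrak m$. Here $x_2>y_1$ and $x_3>y_2$, while $y_1>x_3$ by (2.2.3). So there is a nonzero morphism $g:Y\to X$, and its only nonzero component is at $(y_1,x_3)$. If $f\in M$ lifts $v$, then $fgf$ is a nonzero multiple of $st$ modulo $\mathfrak m^3$. Together with $sv$ and $tv$, this proves the claim.

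Suppose that there are three corners. They are $s^2,st,t^2$, at the positions $(x_i,y_i)$. Applying (2.2.1) to $X\oplus Y$ with blocks $x_i\oplus y_i$ gives $12<4(2+\dim M_0)$. Thus $\dim M_0\ge2$, and $M_0$ contains a nonzero combination of $s^2$ and $t^2$. So $M_1$ contains $s^2t$ or $st^2$, and by using $sv$ it contains both.

The claim implies $\mathfrak mH\subseteq M$. In every case $M_0$ has codimension at most one, and no corner coefficient vanishes on it. ∎

### 2.4. Scalars

A thick object need not admit the scalars of $K$ as endomorphisms, since they may be twisted by a derivation. This twist does not affect the number of representations.

**2.4.1. Proposition.** *Replace $\operatorname{End}X$ by $K\cdot1\oplus\operatorname{rad}(X,X)$ for every thick $X$. The result is a vector space category with the same number of representations as $\mathcal V$ in each dimension vector. Hence it has the same number of indecomposable ones.*

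*Proof.* It is a category by (2.3.1). We treat one $X$ at a time. Nothing changes if $\operatorname{rad}(X,X)=H(X,X)$. So let $X$ be a triple for which $\operatorname{rad}(X,X)$ is given by an equation at $(x_1,x_2)$ and $(x_2,x_3)$.

Enlarging $\operatorname{End}X$ to $K\oplus H(X,X)$ gives a category $\mathcal V'$, again by (2.3.1). Denote its radical by $\operatorname{rad}'$. We have $\mathcal V'(X,X)/\operatorname{rad}(X,X)=K[\epsilon]$ with $\epsilon^2=0$. The two categories to be compared correspond to two subfields $S\subseteq K[\epsilon]$ mapping isomorphically onto $K$.

Let $P$ be the set of points $z$ with $\operatorname{Hom}_K(x_1,z)\subseteq\operatorname{rad}'$. The sum $N_P$ of these points in $N$ is functorial on $\operatorname{add}\mathcal V'$. The point $x_2$ is maximal in $P$. Otherwise a composite through another object would lie in $\operatorname{rad}(X,X)$ and be nonzero at $(x_1,x_2)$ but zero at $(x_2,x_3)$.

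We claim that every point $z$ lies in $P$ or satisfies $\operatorname{Hom}_K(z,x_3)\subseteq\operatorname{rad}'$. This follows from (2.3.1) unless $z\parallel x_2$. If $z\parallel x_2$ is thin, then $x_1>z$ or $z>x_3$ by (2.2.3), and we are done. If it is thick, then by (2.2.3) it belongs to a double and $x_1>z>x_3$. Then $(x_1,z)$ or $(z,x_3)$ is the position of the socle monomial. That monomial is a corner only when there is no other corner, so the claim follows from (2.3.1).

Now fix $N=(X\otimes K^m)\oplus N'$, where $X$ does not occur in $N'$. Let $\pi:\operatorname{Aut}_{\mathcal V'}N\to GL_m(K[\epsilon])$ be the natural surjection. We must show that the number of orbits of $\pi^{-1}GL_m(S)$ on subspaces $U\subseteq N$ of given dimension does not depend on $S$.

Let $L(U)\subseteq K^m$ be the space of $x_2$-components of vectors in $U\cap N_P$. Since $x_2$ is maximal in $P$, we have $L(gU)=\bar gL(U)$, where $\bar g\in GL_m(K)$ is the residue of $\pi(g)$. The following maps $\psi$ lie in $\operatorname{rad}'$ and preserve $U$:

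- a linear form in the $x_1$-component, multiplied by a vector of $U\cap N_P$;
- a linear form on $N$ which vanishes on $U$ and on the points of $P\setminus\{x_2\}$, multiplied by a vector of $x_3\otimes K^m$.

The restriction to $x_2\otimes K^m$ of a form of the second kind can be any form vanishing on $L(U)$. The automorphisms $1+\psi$ therefore show that $\pi(\operatorname{Stab}U)$ contains $1+\epsilon h$ whenever $h$ has image in $L(U)$ or vanishes on $L(U)$. Hence it contains $1+\epsilon h$ whenever $h$ preserves $L(U)$.

Every orbit contains some $U$ for which $L(U)$ is the standard subspace $K^l$. So we count the orbits of $\pi^{-1}\Pi(S)$ on these $U$, where $\Pi$ is the group of block triangular matrices fixing that subspace. Every element of $\Pi(K[\epsilon])$ is of the form $p(1+\epsilon h)$, with $p\in\Pi(S)$ and $h$ preserving $K^l$. These orbits are thus the orbits of $\pi^{-1}\Pi(K[\epsilon])$, which do not depend on $S$. The last assertion follows from the Krull–Schmidt theorem. ∎

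## 3. Gradings and almost split sequences

In this section we prove that a discrete vector space category has finitely many indecomposable representations. Several colours are allowed again.

### 3.1. Tied categories

Suppose that every object of $\mathcal V$ is given as a direct sum of *points*, each of a single colour. Define $>$, $H(X,Y)$ and cycles as before, where $x\parallel y$ now also requires equal colours. We call $\mathcal V$ *tied* if the following conditions hold.

- **(T1)** Every object $X$ is thin or thick. A thin object has one point, $\operatorname{End}X$ is a field, and no proper nonzero $K$-subspace is stable under it. A thick object has two or three one-dimensional points, and $\operatorname{End}X=K\cdot1\oplus\operatorname{rad}(X,X)$.
- **(T2)** The relation $>$ is a strict partial order. Points of the same object and the same colour are comparable.
- **(T3)** If $X$ or $Y$ is thick, then either $\operatorname{rad}(X,Y)=H(X,Y)$, or both are thick and $\operatorname{rad}(X,Y)$ is a $K$-hyperplane of $H(X,Y)$. Its equation then involves two or three positions, with distinct sources and distinct targets. We call this set of positions the *tie* from $X$ to $Y$.
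- **(T4)** There are no cycles.

The category produced by (2.4.1) is tied, and full subcategories of tied categories are tied.

Write $(x,x')\Rightarrow(y,y')$ if $(x,y)$ and $(x',y')$ are distinct positions of one tie. Some morphism then has exactly these two nonzero components. No morphism has exactly one nonzero component in a tie. We call the relation *short* or *long* according as its tie has two or three positions.

**3.1.1. Lemma.** *In a tied category the following statements and their duals hold.*

(1) *If $p\Rightarrow p'$ and $p\Rightarrow p''$ with $p'\ne p''$, then $p'\Rightarrow p''$ or $p''\Rightarrow p'$.*

(2) *If $p\Rightarrow p'\Rightarrow p''$ and $p\Rightarrow p''$, then the first two relations are short.*

(3) *Among three relations starting at the three different pairs of points of a triple, at least one is long.*

*Proof.* For (1) and (2), write $p=(x,x')$, $p'=(y,y')$ and $p''=(z,z')$, in objects $X,Y,Z$.

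(1) We have $Y\ne Z$ by (T3). By (T4) we may assume $y>z$. Let $f$ be a morphism supported exactly on $(x,y)$ and $(x',y')$. Let $g:Y\to Z$ be nonzero at $(y,z)$, with as few nonzero components as possible. Then $gf$ is nonzero at $(x,z)$, hence at another position of that tie, which must be $(x',z')$. So $g$ is supported exactly on $(y,z)$ and $(y',z')$. By its minimality, $p'\Rightarrow p''$.

(2) Otherwise we can choose $f:X\to Y$ and $g:Y\to Z$, nonzero at $(x,y)$ and $(y,z)$, each with two components and involving no common point of $Y$ except $y$. Then $gf$ is supported on $(x,z)$ alone, which is impossible.

(3) Suppose that $(x,x')\Rightarrow(y,y')$, $(x',x'')\Rightarrow(z',z'')$ and $(x'',x)\Rightarrow(w'',w)$ are all short. Their three target objects are then distinct. If $y'>z'$, composition gives a morphism which is nonzero at $(x',z')$ and kills $x''$. This is impossible. By symmetry, $y'\parallel z'$, $z''\parallel w''$ and $w\parallel y$, which contradicts (T4). ∎

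### 3.2. Graded representations

A *grading* of a tied category is a function $h$ from points to $\mathbb Z$ such that
$$h(x)-h(x')=h(y)-h(y')\qquad\text{whenever }(x,x')\Rightarrow(y,y').\tag{$*$}$$
It is *trivial* if $h(x)=a(X)+b(c)$ for some functions $a,b$, where $X$ is the object and $c$ the colour of $x$.

Consider the bipartite graph with objects and colours as vertices and points as edges. Its connected components define the *components* of $\mathcal V$. If $\mathcal V$ is connected, with $o$ objects and $\gamma$ colours, the trivial gradings form a saturated subgroup of rank $o+\gamma-1$. We call $\mathcal V$ *simply connected* if it is connected and all its gradings are trivial.

A grading $h$ defines a *cover* $\mathcal V^h$ with colours $C\times\mathbb Z$. Its objects $X\langle n\rangle$, for $n\in\mathbb Z$, are copies of $X$ in which a point $x$ of colour $c$ has colour $(c,h(x)+n)$. Its morphisms are those of $\mathcal V$ which preserve the new colours.

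By $(*)$, every $\mathcal V(X,Y)$ is a graded space. So the algebra $\Sigma$ of (2.1) is $\mathbb Z$-graded, and the representations of $\mathcal V^h$ are the graded $\Sigma$-modules lying in $\operatorname{rep}\mathcal V$. The points of colour $(c,m)$ correspond bijectively, as an ordered set, to those of colour $c$. In particular, finite full subcategories of $\mathcal V^h$ are tied.

**3.2.1. Lemma.** *Let $\mathcal V$ be discrete and tied, with a grading $h$. Then every representation of $\mathcal V$ lifts to $\mathcal V^h$, and the finite full subcategories of $\mathcal V^h$ are discrete.*

*Proof.* An indecomposable finite dimensional graded $\Sigma$-module is indecomposable as a module, and its underlying module determines it up to shift [13, (3.2), (4.1)]. This gives the second assertion.

Let $M$ be a representation of $k$-dimension $n$, and let $b\ge1$ bound the absolute values of the degrees in $\Sigma$. The group $k^\times$ acts on $\Sigma$ by $a\mapsto\lambda^{\deg a}a$, and so on the finitely many representations with the dimension vector of $M$. The stabilizer of $M$ is infinite. Choose $\lambda$ in it of order greater than $bn^2$, possibly infinite. There is a $k$-linear automorphism $\theta$ of $M$ with $\theta(ma)=\lambda^{\deg a}\theta(m)a$.

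Let $M=\bigoplus M_p$ be the primary decomposition for $\theta$. Then $M_p\Sigma_j\subseteq M_{\lambda^jp}$, where $\lambda$ acts on polynomials by scaling their roots. Join $p$ to $\lambda^jp$ by an edge with label $j$ whenever both occur and $|j|\le b$. If a simple circuit has total label $s$, then $|s|\le bn$, and $\lambda^s$ permutes the roots of some $p$. So $\lambda^s$ has order at most $n$, which forces $s=0$. The labels are therefore differences of a function of $p$, and this function grades $M$. ∎

The *support* of $\varphi:N\to U$ is the full subcategory of the objects occurring in $N$, with the colours of their points. If $\varphi$ is indecomposable and $N\ne0$, then its support is connected and contains the colours of $U$.

**3.2.2. Proposition.** *Let $\mathcal V$ be discrete and tied, and let $M$ be indecomposable and different from the $S_c$. By finitely many times restricting to the support and lifting to a cover, one obtains an indecomposable representation whose support is discrete, tied and simply connected.*

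*Proof.* If the support has a nontrivial grading, lift by (3.2.1). The new support maps onto the old one, on objects and on colours. If both maps were bijective, the grading would be trivial. So the total number of objects and colours increases. It never exceeds $2\dim_KN$. ∎

### 3.3. Separation

An object $X$ is a *sink* if $\operatorname{rad}(X,-)=0$. The *classes* of $X$ are those of the equivalence relation on its points generated by the pairs $p$ for which there is a relation $p'\Rightarrow p$.

**3.3.1. Proposition.** *Let $\mathcal V$ be tied and simply connected, with at least one object.*

(1) *There is a sink.*

(2) *Let $\mathcal V'$ be obtained by deleting any sink $X$ and keeping all colours. Then the components of $\mathcal V'$ are simply connected. Two points of $X$ have their colours in the same component if and only if they are in the same class.*

*Proof.* Let $\mathcal V$ have $o$ objects and $\gamma$ colours.

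(1) For each object $X$, join two of its points if a relation starts at that pair. Let $c(X)$ be the number of components of this graph, and $|X|$ the number of its points.

Call $p\Rightarrow p''$ *minimal* if there is no $p'$ with $p\Rightarrow p'\Rightarrow p''$. Use (3.1.1)(2) and induction on the number of points between the first entries of $p$ and $p''$. This shows that the equation $(*)$ of a nonminimal relation is a sum of equations of short minimal relations. By (3.1.1)(1), at most one minimal relation starts at each pair. Counting unordered pairs, $X$ thus contributes at most $|X|-c(X)$ minimal equations, unless it contributes three.

In that case one of the three is long, by (3.1.1)(3), and we discard it. It follows from the two other equations of its tie. Each of those is either minimal and retained, or a sum of short minimal ones, which are never discarded. So $\sum(|X|-c(X))$ equations define the gradings, and therefore
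$$o+\gamma-1\ \ge\ \sum_Xc(X).$$

Minimal points for $>$ are isolated in the graphs above, and every colour has a minimal point. If every object had a nonminimal point, we would get $\sum c(X)\ge o+\gamma$. Hence some object has only minimal points, and it is a sink.

(2) Let $X$ have $b$ classes, and let $\mathcal V'$ have $b'$ components. Every component contains a colour of $X$, and the colours of a class lie in one component. So $b'\le b$.

Given a grading of $\mathcal V'$, the relations ending in $X$ prescribe certain differences $h(x)-h(x')$. Each difference is well defined, by the dual of (3.1.1)(1). If three differences are prescribed, they come from one long tie, by the dual of (3.1.1)(3), and so are compatible. Thus the grading extends to $\mathcal V$, with $b$ free parameters.

The gradings of $\mathcal V'$ therefore have rank $o+\gamma-1-b$, while the trivial ones have rank $o-1+\gamma-b'$. It follows that $b'=b$ and that all gradings of $\mathcal V'$ are trivial. ∎

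### 3.4. Almost split sequences

The category $\operatorname{rep}\mathcal V$ consists of the $\Sigma$-modules filtered by the modules $(X\to0)$ and the projective modules $S_c$. There are no extensions between modules of the first kind. By [20, Theorems 1 and 2], this extension-closed subcategory is functorially finite.

By [2], every indecomposable representation $M$ has a minimal left almost split morphism. If $M$ is not projective, it ends an almost split sequence $0\to\tau M\to E\to M\to0$ in $\operatorname{rep}\mathcal V$. The rings $\operatorname{End}M$ and $\operatorname{End}\tau M$ have isomorphic residue algebras.

The *depth* of an indecomposable $M$ is the supremum of the lengths of chains of nonzero nonisomorphisms between indecomposables ending in $M$. The terms of such chains, including $M$, are its *predecessors*.

**3.4.1. Proposition.** *Let $\mathcal V$ be discrete, tied and simply connected. Then $\operatorname{rep}\mathcal V$ is finite, and every indecomposable $M$ has finite depth. In particular, $M$ is a brick. Moreover, $\operatorname{End}M$ is isomorphic to $K$ or to $\operatorname{End}X$ for a thin object $X$.*

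*Proof.* We use induction on the number of objects; the case of none is clear. Let $X$ be any sink, and let $\mathcal V'$ be as in (3.3.1). The proposition holds for the components of $\mathcal V'$. Let $g:X^-\to X$ be minimal right almost split in $\operatorname{add}\mathcal V$, and view $g$ as a representation $P^-$ of $\mathcal V'$. Then $(g,1):P^-\to P_X$ is right almost split.

*Step 1. Indecomposable summands of $P^-$ in the same component are isomorphic.* By the minimality of $g$, every nonzero summand of $P^-$ has a nonzero target space.

Let $X$ be thick. Its points have distinct colours by (T2). So an idempotent endomorphism of $P^-$ acts on the target $X$ by a diagonal idempotent, and composition with it preserves $\operatorname{rad}(-,X)$. It is therefore constant on each class. By (3.3.1), there is just one summand in each component.

Let $X$ be thin. Since depths are finite in $\operatorname{rep}\mathcal V'$, some isotypic part of $P^-$ has no nonzero map to the other parts. Endomorphisms of $X$ lift to $P^-$, so the target space of this part is stable under $\operatorname{End}X$. By (T1), this part is all of $P^-$.

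*Step 2. Let $L$ be a predecessor in $\operatorname{rep}\mathcal V'$ of a summand of $P^-$. If $f:M\to L$ is nonzero and $M$ is indecomposable, then $M\in\operatorname{rep}\mathcal V'$.*

Suppose that $M=(N_0\oplus X^m\to U)$, with $m>0$ and $N_0\in\operatorname{add}\mathcal V'$. Composing with $1\oplus g^m$ gives $M'=(N_0\oplus(X^-)^m\to U)$. There is an exact sequence
$$0\to(P^-)^m\to M'\oplus P_X^m\to M\to0.$$
Every indecomposable summand of $M'$ receives a nonzero map from $P^-$, since otherwise it would split off $M$.

As $X$ is a sink, the composite $M'\to M\to L$ is nonzero. Let it be nonzero on the indecomposable summand $M_1$. We obtain a chain of nonzero maps from a summand of $P^-$, through $M_1$ and $L$, to a summand of $P^-$. By Step 1 and finiteness of depth, they are all isomorphisms. So $f$ is a retraction and $M\cong L$, a contradiction.

*Step 3. All indecomposable projectives have finite depth.* Step 2 shows this for $P_X$ whenever $X$ is a sink. By induction, $\mathcal V'$ has no oriented cycle of nonzero radical morphisms, and hence neither has $\mathcal V$. So every $P_Y$ and every $S_c$ is a predecessor of $P_X$ for some sink $X$.

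*Step 4.* Let $\mathcal P$ be the class of indecomposables of finite depth. We claim that if $L\in\mathcal P$ and $L\to M$ is irreducible with $M$ indecomposable, then $M\in\mathcal P$. Use induction on the depth of $L$. By Step 3, we may assume that there is an almost split sequence $0\to\tau M\to E\to M\to0$. Then $\tau M$ has smaller depth than $L$, so all summands of $E$ lie in $\mathcal P$. Nonisomorphisms from indecomposables to $M$ factor through $E$, whence $M\in\mathcal P$.

Every $M\in\mathcal P$ is a brick, and $\tau^nM$ is projective for some $n$. So $\operatorname{End}M$ is as stated, and $q(\underline{\dim}\,M)$ is bounded on $\mathcal P$. By (1.3.1) and discreteness, $\mathcal P$ is finite.

Finally, let $M$ be any indecomposable. Choose $L\in\mathcal P$ of maximal depth with $\operatorname{Hom}(L,M)\ne0$; this is possible by Step 3. If $L\not\cong M$, a nonzero map $L\to M$ factors through the minimal left almost split morphism of $L$. This contradicts the choice of $L$. Hence $M\in\mathcal P$. ∎

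### 3.5. Finiteness

**3.5.1. Theorem.** *Let $W:\mathcal N\to\operatorname{mod}A$ be as in (1.1), with $A$ semisimple. If $\mathcal S(W)$ is discrete, then it is finite.*

*Proof.* Factoring out the kernel of $W$, we may take $R=k$. Suppose first that $A=K$ is a purely inseparable field extension. By (1.1.1), we may assume the hypotheses of Section 2. By (2.4.1), we may then consider a discrete tied category $\mathcal V$ with one colour and, say, $s$ points. It suffices to bound the dimensions of its indecomposable representations $M\ne S_c$.

Lift $M$ as in (3.2.2) to a representation $\widetilde M$ with support $\mathcal W$ and Tits form $q$. The points of any one colour of $\mathcal W$ embed, as an ordered set, into the points of $\mathcal V$. So the coefficients of $q$ and the degrees in its graph are bounded in terms of $\mathcal V$. By (3.4.1), so is
$$q(\underline{\dim}\,\widetilde M)\le\dim_k\operatorname{End}\widetilde M.$$
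The objects of $\mathcal W$ are bricks, since the $P_X$ are. Hence $q(e_i)$ divides $(e_i,e_j)$ for all $i,j$.

Suppose that $M$ is large. Apply (1.3.2) to the indices where $\underline{\dim}\,\widetilde M$ is nonzero, to get a line of length $2s+4$. Negative coefficients occur only between an object and a colour. So the line contains an alternating sequence
$$c_1,\ X_1,\ c_2,\ \dots,\ X_{s+1},\ c_{s+2}.$$
Choose points $x_i$ and $x_i'$ of $X_i$ with colours $c_i$ and $c_{i+1}$. There are no nonzero morphisms between $X_i$ and $X_{i+1}$, so $x_i'\parallel x_{i+1}$. Two of the points $x_i$ have the same image in $\mathcal V$. The part of the sequence between them projects to a cycle, contrary to (T4). This settles the case $A=K$.

In general, by (1.1.1) and Morita equivalence, we may assume that $A=K_1\times\dots\times K_n$ with each $K_i$ purely inseparable over $k$. By induction on $n$, the objects $(N,U)$ whose last component $U_n$ is zero form a finite category. The choice of $U_n$ is a discrete problem over this category, with algebra $K_n$. The first case applies. ∎

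## 4. Bimodule problems

In this section we give a reduction to the semisimple case, which will serve both for bimodule problems and for orders.

### 4.1. The reduction

Let $K$ now be any finite dimensional division $k$-algebra. Let $F$ be a functor from a finite additive category to finite dimensional right $K$-spaces. Consider the maps $u:K^n\to F(N)$, as in the matrix form of (1.1). Fix $\xi\in F(N_0)$ with $\xi K\subseteq F(\operatorname{End}N_0)\xi$. Call $u$ *admissible* if for every linear form $\lambda$ on $K^n$ there is $g:N\to N_0$ with $F(g)u=\xi\lambda$.

**4.1.1. Lemma.** *If there are finitely many admissible maps up to isomorphism for each $N$ and $n$, then there are finitely many indecomposable admissible maps.*

*Proof.* The spaces $F_0(N)=\{F(h)\xi\mid h:N_0\to N\}$ form a subfunctor. Put $\bar F=F/F_0$. For any $u:K^n\to F(N)$, let
$$u^+=(u,\xi^{\oplus n}):K^n\to F(N\oplus N_0^n).$$
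This map is admissible, and its reduction modulo $F_0$ is the direct sum of $\bar u$ and $(0\to\bar F(N_0^n))$. So the problem for $\bar F$ is discrete. By (3.5.1) it is finite. Let $u_1,\dots,u_r$ be lifts of its indecomposable objects.

Let $u$ be admissible. Up to isomorphism, $\bar u=\bar v$ for a direct sum $v$ of copies of the $u_i$. Then $u-v=F(h)\xi^{\oplus n}$ for some $h:N_0^n\to N$, so $u^+\cong v^+$. Also $F(g)u=\xi^{\oplus n}$ for some $g:N\to N_0^n$, so $u^+\cong u\oplus(0\to F(N_0^n))$. Hence every indecomposable summand of $u$ is a summand of some $u_i^+$. ∎

Now let $A,G$ be artin algebras and $\Theta:\operatorname{mod}G\to\operatorname{mod}A$ an exact functor. Let $\mathcal N$ be finite, with functors $W:\mathcal N\to\operatorname{mod}A$ and $V:\mathcal N\to\operatorname{mod}G$ and a natural epimorphism $\pi:W\to\Theta V$. We assume:

**(E)** Every module in $\operatorname{mod}G$ embeds in some $V(Q)$ with the following property: every homomorphism from a submodule of any $V(N)$ to $V(Q)$ is induced by a morphism $N\to Q$.

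A *pair* $(Z,B)$ consists of $Z\in\operatorname{mod}G$ and a submodule $B\subseteq\Theta Z$. It is *generating* if $B\not\subseteq\Theta Z'$ for every proper submodule $Z'$. A sequence of pairs is exact if it is exact in both entries.

For $(N,U)\in\mathcal S(W)$, let $V_U$ be the smallest submodule of $V(N)$ with $\pi U\subseteq\Theta V_U$. Then $\rho(N,U)=(V_U,\pi U)$ defines an additive functor to generating pairs.

**4.1.2. Proposition.** *Let $T_1,\dots,T_r$ be generating pairs which are bricks, with $\operatorname{Hom}(T_j,T_i)=0$ for $j>i$. Suppose that $\mathcal T=\operatorname{add}(T_1\oplus\dots\oplus T_r)$ is closed under extensions. If $\mathcal C=\rho^{-1}(\mathcal T)$ is discrete and $\rho^{-1}(0)$ is finite, then $\mathcal C$ is finite.*

*Proof.* Put $\mathcal C_t=\rho^{-1}\operatorname{add}(T_t\oplus\dots\oplus T_r)$. By descending induction, we assume that $\mathcal C_{t+1}$ is finite and show that $\mathcal C_t$ is finite. Write $T=T_t=(Z,B)$ and $K=\operatorname{End}T$. For $M'=(N,U')\in\mathcal C_{t+1}$, let $F(M')$ be the right $K$-space of all $(b,c)$, where
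$$b:B\to W(N)/U'\quad\text{and}\quad c:Z\to V(N)/V_{U'}$$
are homomorphisms with $\pi b=\Theta(c)|_B$. A map $u:K^n\to F(M')$ amounts to such data $(b,c)$ on $T^n$. Call $u$ *regular* if $c$ is injective.

Let $u$ be regular. Then $b$ is injective too. Let $U\subseteq W(N)$ be the preimage of the image of $b$, and put $M=(N,U)$. As $T^n$ is generating, $V_U/V_{U'}=c(Z^n)$. We get an exact sequence
$$0\to\rho M'\to\rho M\to T^n\to0,$$
so $M\in\mathcal C$. Since $\operatorname{Hom}(\rho M',T)=0$, the epimorphism $\rho M\to T^n$ is determined by $M$ up to $GL_n(K)$. Moreover, $U'$ is the kernel of $U\to B^n$. Thus $u\mapsto M$ is injective on isomorphism classes, and it respects direct sums. In particular, there are finitely many regular maps for each $M'$ and $n$.

Every $M=(N,U)\in\mathcal C_t$ arises in this way. Indeed, write $\rho M=T^n\oplus T'$, where $T'$ is a sum of $T_j$ with $j>t$, and let $U'$ be the kernel of $U\to B^n$.

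Embed $Z\subseteq V(Q)$ as in (E). Put $N_0=(Q,\ker\pi)\in\rho^{-1}(0)$, and let $\xi\in F(N_0)$ be given by the inclusions. We claim that regular is equivalent to admissible. If $u$ is admissible, the coordinate forms show that $c$ is injective.

Conversely, let $u$ be regular and let $\lambda:T^n\to T$. By (E), the composite
$$V_U\to Z^n\xrightarrow{\ \lambda\ }Z\subseteq V(Q)$$
is induced by some $g:N\to Q$. As $V(g)$ kills $V_{U'}$, this is a morphism $M'\to N_0$, and $F(g)u=\xi\lambda$.

Applied to the regular map $\xi$, this argument also gives $\xi K\subseteq F(\operatorname{End}N_0)\xi$. Now (4.1.1) shows that $\mathcal C_t$ is finite. ∎

### 4.2. The theorem for bimodule problems

**4.2.1. Theorem.** *Let $\mathcal N$ be a finite additive category, $A$ an artin algebra and $W:\mathcal N\to\operatorname{mod}A$ a functor. If $\mathcal S(W)$ has infinitely many indecomposable objects, then it has infinitely many with the same $N$.*

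*Proof.* By the Krull–Schmidt theorem, it suffices to show that a discrete $\mathcal S(W)$ is finite. We use induction on the length of $W$. Let $W'$ be a maximal subfunctor, and let $\pi:W\to W/W'$ be the projection.

The simple functor $W/W'$ is killed by the radicals of $A$ and $\mathcal N$. It is nonzero on just one indecomposable $Q$, say with value $I$. Put $D=\operatorname{End}Q/\operatorname{rad}(Q,Q)$ and $V(N)=\mathcal N(Q,N)/\operatorname{rad}(Q,N)$. Then $W/W'=\Theta V$, where $\Theta=-\otimes_DI$. Condition (E) holds, because $D$ is a division ring and $V$ is full and dense.

The pairs $(Z,B)$ are the representations of a species having no simple summand with $Z=0$. Each pair has the form $(V(Q^n),\pi U)$. So the species has finitely many representations in each dimension, and (1.2.2) applies. Let $\mathcal T$ be the category of all generating pairs, which is closed under summands and extensions. Then $\rho^{-1}(\mathcal T)=\mathcal S(W)$, and $\rho^{-1}(0)=\mathcal S(W')$ is finite by induction. Apply (4.1.2). ∎

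Let $\Lambda$ be a graded $k$-algebra given by a locally finite quiver with homogeneous relations. The category $\operatorname{gproj}\Lambda$ is Hom-finite and Krull–Schmidt, with indecomposable objects $P_a\langle s\rangle$; see [15, (2.12.2)]. The *graded Betti number* $\beta_{i,a,s}$ of an object of $K^b(\operatorname{gproj}\Lambda)$ is the multiplicity of $P_a\langle s\rangle$ in degree $i$ of its minimal representative.

**4.2.2. Corollary.** *Fix a finite set of triples $(i,a,s)$. If infinitely many indecomposable objects of $K^b(\operatorname{gproj}\Lambda)$ have graded Betti numbers supported in this set, then infinitely many of them have the same graded Betti numbers. The same holds for finitely presented graded modules and the Betti numbers of their minimal presentations.*

*Proof.* After a shift, the set determines objects $P^0,P^{-1},\dots$ of $\operatorname{gproj}\Lambda$. Let $\mathcal K_n$ be the category of complexes $C^{-n}\to\dots\to C^0$ with radical differentials and $C^i\in\operatorname{add}P^i$. Suppose that there are finitely many such complexes with any given terms. If $\mathcal K_{n-1}$ is finite, then $\mathcal K_n$ is the matrix form of the problem given by
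$$W(C)=\{f\in\operatorname{rad}(P^{-n},C^{1-n})\mid df=0\}.$$
By (4.2.1) and induction, every $\mathcal K_n$ is finite. The statement on modules follows from the case $n=1$. ∎

The next statement covers the modules with standard filtrations over quasi-hereditary and standardly stratified algebras.

**4.2.3. Corollary.** *Let $\Delta_1,\dots,\Delta_n$ be indecomposable modules in $\operatorname{mod}A$, with $\operatorname{Hom}(\Delta_j,\Delta_i)=0$ for $j>i$ and $\operatorname{Ext}^1(\Delta_j,\Delta_i)=0$ for $j\ge i$. If there are infinitely many indecomposable modules filtered by the $\Delta_i$, then there are infinitely many of the same length.*

*Proof.* A filtered module has a functorial submodule filtered by $\Delta_2,\dots,\Delta_n$, with quotient in $\operatorname{add}\Delta_1$. So the filtered modules are classified by the matrix form of the problem $W=\operatorname{Ext}^1(\Delta_1,-)$. Use (4.2.1) and induction on $n$. ∎

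## 5. Lattices over orders

In this section $R$ is a complete discrete valuation ring, with uniformizer $\varpi$ and fraction field $\mathbb F$. We let $\Lambda$ be an $R$-order in a separable $\mathbb F$-algebra. A *lattice* is a left $\Lambda$-module which is free of finite rank over $R$.

### 5.1. The first infinite family

**5.1.1. Proposition.** *If $\Lambda$ has finitely many lattices of each rank, then it has finitely many indecomposable lattices.*

*Proof.* The hypothesis passes to overorders, and these satisfy the ascending chain condition. So we may assume the conclusion for all proper overorders. Over a hereditary order all lattices are projective. We may thus assume that $\Lambda$ is not hereditary.

Put $J=\operatorname{rad}\Lambda$. Then $\{x\in\mathbb F\Lambda\mid xJ\subseteq J\}$ is a proper overorder [18, (39.11), (39.14)]. Choose a minimal proper overorder $\Gamma$ inside it. The ring $\Lambda+J\Gamma$ differs from $\Gamma$ by Nakayama's lemma, so $J\Gamma\subseteq\Lambda$. Since $(J\Gamma)^n=J^n\Gamma\subseteq\varpi\Lambda$ for large $n$, we get $J\Gamma=J$. Thus $J$ is an ideal of $\Gamma$, and the semisimple algebra $A=\Lambda/J$ is a maximal subring of $G=\Gamma/J$.

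Let $\mathcal N$ be the finite category of $\Gamma$-lattices, and put
$$V(N)=\{v\in\mathbb FN/N\mid Jv=0\}.$$
Let $\Theta$ be restriction from $G$ to $A$, let $W=\Theta V$, and let $\pi$ be the identity. To verify (E), take $Q=\operatorname{Hom}_R(\Gamma,R)^n$. Then $\mathbb FQ/Q$ is an injective $\Gamma$-module, and it contains a copy of every $G$-module of $k$-dimension at most $n$. As $R$ is complete, every homomorphism $\mathbb FN/N\to\mathbb FQ/Q$ comes from a homomorphism $N\to Q$.

Let $\mathcal T$ consist of the generating pairs $(Z,B)$ such that $B$ contains no nonzero $G$-submodule. It is closed under summands and extensions. For a $\Lambda$-lattice $M$, the largest $\Gamma$-sublattice $N$ contains $JM$. The functor $M\mapsto(N,M/N)$ is an equivalence from $\Lambda$-lattices to $\rho^{-1}(\mathcal T)$. So this category is discrete.

Every $(Z,B)\in\mathcal T$ is of the form $\rho(Q,B)$, with the rank of $Q$ bounded in terms of $\dim_kZ$. Hence $\mathcal T$ has finitely many objects in each dimension. We now identify $\mathcal T$ with a full category of representations of a species which omits only finitely many indecomposables.

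Suppose first that $G$ is semisimple. Consider the species whose representations are the $A$-linear maps $B\to\Theta Z$. An indecomposable representation which is not an injective map, or is not generating, is simple. If $B$ contains a simple $G$-submodule $Z'$, then $(Z',Z')$ splits off. So only finitely many indecomposables lie outside $\mathcal T$.

Suppose next that $G$ is not semisimple. Let $I$ be a minimal ideal contained in $\operatorname{rad}G$. Then $I^2=0$, and $G=A\oplus I$ by the maximality of $A$. For $(Z,B)\in\mathcal T$, the intersection $B\cap IB$ is a $G$-submodule, so $Z=B\oplus IB$. Sending $(Z,B)$ to $I\otimes_AB\to IB$ identifies $\mathcal T$ with the representations of the species $I$ having no simple summand.

In both cases, (1.2.2) shows that $\mathcal T$ is as required in (4.1.2). Since $\rho^{-1}(0)\simeq\mathcal N$ is finite, that proposition completes the proof. ∎

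### 5.2. The second Brauer–Thrall conjecture

**5.2.1. Theorem.** *Let $\Lambda$ be an order in a separable algebra over a complete discrete valuation ring with infinite residue field. If $\Lambda$ has infinitely many indecomposable lattices, then there are infinitely many integers $n$ such that it has infinitely many indecomposable lattices of rank $n$.*

*Proof.* By (5.1.1), there is at least one such integer. Suppose that there is a largest one, say $b$. We adapt Smalø's argument [24].

The category of lattices has almost split sequences [1, 21], and its Auslander–Reiten quiver is locally finite. If $P\to M$ is a projective cover, then $\tau M$ embeds in $\operatorname{Hom}_R(\operatorname{Hom}_\Lambda(P,\Lambda),R)$. So there is a constant $C$ such that $\operatorname{rk}X\le C\operatorname{rk}Y$ for every irreducible map $X\to Y$ between indecomposables.

By Maranda's theorem [8, (30.19)], reduction modulo a fixed power of $\varpi$ preserves indecomposability. It also preserves nonisomorphisms. The Harada–Sai lemma therefore gives an integer $m$ such that every composite of $m$ nonisomorphisms between indecomposable lattices of rank at most $b$ vanishes modulo $\varpi$.

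Let $M$ be indecomposable of rank $b$. Choose a map from an indecomposable projective to $M$ which is nonzero modulo $\varpi$. Factor it repeatedly through minimal right almost split morphisms. We obtain either a path of fewer than $m$ irreducible maps from a projective to $M$, or a path of $m$ irreducible maps ending in $M$ whose composite is nonzero modulo $\varpi$. In the second case, the path contains a lattice whose rank lies in $(b,Cb]$.

There are finitely many indecomposable lattices which are projective or have rank in this interval. So all the lattices $M$ lie within distance $m$ of a finite subset of a locally finite quiver. This contradicts the choice of $b$. ∎

**5.2.2. Corollary.** *Suppose that $k$ is uncountable. If the Auslander–Reiten quiver of $\Lambda$ has at most countably many components, then it is finite.*

*Proof.* The components are countable, so there are countably many lattices. The ring $\Lambda/\varpi^m\Lambda$ need not be a $k$-algebra, so we argue through the proof of (5.1.1). In the reductions (1.1.1), (3.5.1), (4.1.1) and (4.1.2), countability of the set of isomorphism classes is inherited in the same way as discreteness. It therefore suffices to show that a species, or a problem (1.1) over $k$ with $A$ semisimple, is discrete as soon as it has countably many objects.

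For a fixed size, these objects are the orbits on a finite dimensional $k$-space as in (1.2.1). The proof of (1.2.1) works with countably many orbits, since an affine space over an uncountable field is not a countable union of proper closed subsets. This gives (1.2.2) and all of Section 2. In (3.2.1), a subgroup of countable index in $k^\times$ is still infinite. In (3.4.1), the class $\mathcal P$ has bounded dimension, so it is finite by the Harada–Sai argument of (5.2.1). Thus (3.5.1) bounds the dimensions of the indecomposables of the tied category, and the same argument shows that they are finite in number. By (2.4.1), the original problem is discrete. ∎

### 5.3. Finite residue fields

If $k$ is finite, as it is for $\mathbb Z_p$-orders, then there are only finitely many lattices of each rank. The rank must then be compared with $\delta(M)=\dim_k(\operatorname{End}M/\operatorname{rad}\operatorname{End}M)$.

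**5.3.1. Theorem.** *Let $k$ be finite. If $\Lambda$ has infinitely many indecomposable lattices, then for some $d$ infinitely many of them satisfy $\operatorname{rk}M\le d\,\delta(M)$.*

*Proof.* Suppose not. Let $X_d$ be the sum of the finitely many indecomposable lattices satisfying this inequality. Let $R_n$ be the unramified extension of degree $n$, and let $R'$ be the completion of $\bigcup R_n$.

Every $\Lambda\otimes R'$-lattice $M'$, say of rank $d$, is extended from a $\Lambda\otimes R_n$-lattice $M_n$ for some $n$. Indeed, its rational span descends, because division algebras over local fields have unramified splitting fields. The lattice then descends because $R'/\varpi^mR'=\bigcup_n R_n/\varpi^mR_n$.

Let $X$ occur with multiplicity $\mu>0$ as an indecomposable summand of the $\Lambda$-lattice $M_n$. The residue field of $R_n$ embeds in the ring of $\mu\times\mu$ matrices over $\operatorname{End}X/\operatorname{rad}\operatorname{End}X$. Hence $n\le\mu\,\delta(X)$. Since $\mu\operatorname{rk}X\le nd$, the lattice $X$ is a summand of $X_d$.

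As $R_n$ is separable over $R$, the lattice $M_n$ is a summand of $M_n\otimes_RR_n$. Therefore $M'\in\operatorname{add}(X_d\otimes R')$. By (5.1.1), $\Lambda\otimes R'$ has finitely many indecomposable lattices, so they all lie in $\operatorname{add}(X_d\otimes R')$ for one $d$.

For any $\Lambda$-lattice $M$, the composition map
$$\operatorname{Hom}(X_d,M)\otimes\operatorname{Hom}(M,X_d)\to\operatorname{End}M$$
thus becomes surjective over $R'$. By faithful flatness it is surjective, that is, $M\in\operatorname{add}X_d$. This is a contradiction. ∎
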